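\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\A}{\mathscr{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\OO}{\mathscr{O}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Stein manifolds as envelopes of holomorphy]{Parallelisable Stein manifolds \\ as envelopes of holomorphy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine which complex manifolds occur as envelopes of holomorphy of domains in $\C^n$, $n\geq 2$.  They are precisely the connected parallelisable Stein manifolds of dimension $n$.  We also give a necessary and sufficient condition for a Stein Riemann domain, with its given projection, to be such an envelope.  The condition can fail for a domain with two sheets, but it holds for all coverings of pseudoconvex domains and for a generic projection.  As an application, we classify the manifolds that arise from centre-homotopy classes of analytic discs deformable to constants.
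\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
Envelopes of holomorphy are among the oldest objects of several complex variables.  By the work of Cartan and Thullen \cite{CartanThullen1932} and Oka \cite{Oka1953}, the holomorphic functions on a domain $W$ in $\C^n$ extend simultaneously to a Stein manifold spread over $\C^n$, in general with many sheets.  Much effort has gone into understanding the sheets (see for example \cite{FornaessZame1983}, \cite{JorickeShcherbina2004}, \cite{Jupiter2006}, \cite{LarussonShafikov2009}, and the monograph \cite{JarnickiPflug2000}).  In particular, Forn\ae ss and Zame \cite{FornaessZame1983} compared the number of sheets of a Riemann domain with that of its envelope.  Stout \cite{Stout2006} found a domain whose envelope is not even diffeomorphic to a domain in $\C^n$.  J\"oricke \cite{Joricke2009} described the envelope in terms of analytic discs with boundary in $W$.  L\'arusson and Poletsky \cite{LarussonPoletsky2013} built a space $X_W$ over the ambient manifold $X$ from such discs, and used it to express their conditions for a disc formula for plurisubharmonic subextensions (see also \cite{Drnovsek2015}).

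Behind this work lies an inverse problem: which manifolds are envelopes of domains in $\C^n$?  An envelope is connected and Stein, and its tangent bundle is trivial.  We prove that for $n\geq 2$ there is no other restriction.  {\it Every connected parallelisable Stein manifold of dimension $n\geq 2$ is biholomorphic to the envelope of holomorphy of a domain in $\C^n$} (Theorem \ref{t:main}).  We also solve the problem with the projection to $\C^n$ prescribed (Theorem \ref{t:criterion}).  Then there is an obstruction (Example \ref{e:failure}), but it vanishes for coverings of pseudoconvex domains (Example \ref{e:coverings}) and for a generic projection (Theorem \ref{t:generic}).  Our domains are thin neighbourhoods of totally real polyhedra.  These are large enough to force holomorphic extension, yet small enough that polyhedra on different sheets can be given disjoint projections.

The main theorem presupposes that a parallelisable Stein manifold admits a local biholomorphism to $\C^n$.  This was a long-standing problem (\cite{Gromov1986}, p.~70; \cite{Forstneric2003}, Problem 1), and it is solved in the recent preprint \cite{Preprint2026}.  To control a local biholomorphism at infinity, we need to approximate one of its components while keeping the others fixed (Theorem \ref{t:runge}; compare \cite{Forstneric2003}, Problem 3).  We claim no priority for this tool, but we prove it in full, so that nothing here depends on \cite{Preprint2026}.  The proof combines Gromov's convex integration, Forstneri\v c's idea of gluing noncritical functions by changing the source variable, and the theorem of Ahlfors and Bers.

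Finally, we combine our result with J\"oricke's to show that the largest Hausdorff quotient of the principal component of $X_W$ can be any connected parallelisable Stein manifold, and nothing else (Theorem \ref{t:discs}).

\section{A criterion for a Riemann domain to be an envelope}

\noindent
We first fix our terminology.  Throughout, $n\geq 2$, $\D$ is the open unit disc, and $\T=\partial\D$.  A domain is a nonempty connected open set.  A {\it Riemann domain} $(R,p)$ is a connected Hausdorff complex manifold $R$ with a local biholomorphism $p:R\to\C^n$.  A {\it ball} in $R$ is an open set that $p$ maps bijectively onto a Euclidean ball.  If two balls meet, then $p$ maps their intersection bijectively onto the intersection of their images, so the intersection is connected.

We call a nonempty open subset $\Omega$ of a connected complex manifold $R$ {\it full} if every holomorphic function on $\Omega$ extends holomorphically to $R$.  Then $\Omega$ is connected, and every holomorphic map from $\Omega$ to a Stein manifold extends to $R$.  We use the following standard facts \cite{JarnickiPflug2000}.  A Riemann domain is Stein if and only if minus the logarithm of its boundary distance is plurisubharmonic.  The envelope of holomorphy $\widetilde G$ of a Riemann domain $G$ is a Stein Riemann domain, and maps from $G$ to Stein manifolds extend to it.  A Stein Riemann domain $(R,p)$ is the envelope of a domain $W\subset\C^n$ if and only if $p$ has a continuous section over $W$ with full image.

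Say that a subset of $\C^n$ is {\it thin} if it lies in a finite union of totally real affine subspaces.  Since $n\geq 2$, such a subspace has real codimension at least $2$, and it is a classical consequence of Hartogs' theorem that it is removable for holomorphic functions.  Removing one subspace at a time, we see that the complement of a finite union of them is full in every ball.  We also need the following instance of general position.
\begin{itemize}
\item[(G)]  Let $E$ be thin.  A path in $R$ whose end points have distinct projections can be uniformly approximated by paths with the same end points, which $p$ maps injectively onto polygonal arcs that meet $E$ at most in their end points.
\end{itemize}
Indeed, approximate the projected path by a polygonal one with at least two intermediate vertices, and move these vertices generically.  The affine span of a point and a subspace of codimension at least $2$ is a proper subspace, so the segments avoid $E$ as required.  Since $2n\geq 4$, they meet each other only in common vertices.

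A {\it skeleton} in $R$ is a compact connected set $S$ such that $p|S$ is injective and $p(S)$ is thin.  Let $S$ be any subset of $R$, $U$ be a domain in $R$, and $o\in S\cap U$.  We say that $S$ {\it controls $U$ from $o$} if for every function $f$ holomorphic near $S$, there is $F\in\OO(U)$ with $F=f$ near $o$.  By the identity theorem, $F=f$ then holds near every path in $S\cap U$ that starts at $o$.

\begin{lemma}  \label{l:skeleton}
Let $(R,p)$ be a Stein Riemann domain, $\Omega\subset R$ be full, $U\Subset R$ be a domain, and $O$ be a nonempty open subset of $U\cap\Omega$.  For every thin set $E$, there is a skeleton $S\subset\Omega$ with $p(S)\cap E=\varnothing$ that controls $U$ from some point of $O$.
\end{lemma}

We postpone the proof and first derive our criterion.  Note that injectivity plays no part in the second condition.

\begin{theorem}  \label{t:criterion}
For a Stein Riemann domain $(R,p)$ over $\C^n$, $n\geq 2$, the following are equivalent.
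\begin{enumerate}
\item  $(R,p)$ is the envelope of holomorphy of a domain in $\C^n$.
\item  There is a domain $X\subset\C^n$ and full subsets $\Omega_1\supset\Omega_2\supset\cdots$ of $R$ contained in $p^{-1}(X)$, such that each compact subset of $X$ meets $p(\Omega_k)$ for only finitely many $k$.
\end{enumerate}
If {\rm (2)} holds, then there is a closed connected subset $\Sigma$ of $X$, which is a locally finite union of thin compact sets, and a neighbourhood $W_0\subset X$ of $\Sigma$, such that $(R,p)$ is the envelope of every domain $W$ with $\Sigma\subset W\subset W_0$.
\end{theorem}

\begin{proof}
Suppose $(R,p)$ is the envelope of $W$, with section $s:W\to R$.  Exhaust $W$ by nonempty compact sets $A_1\subset A_2\subset\cdots$, each in the interior of the next.  Let $G_k$ be the unbounded component of $\C^n\setminus A_k$, and let $W_k$ be the union of $W$ and all the bounded components.  Then $W_k$ and $G_k$ are domains with union $\C^n$, so their intersection $W\cap G_k$ is connected by the Mayer--Vietoris sequence.  It is the complement of a compact subset of $W_k$.  By Hartogs' theorem, holomorphic functions extend from $W\cap G_k$ to $W_k\supset W$.  Thus (2) holds with $X=W$ and $\Omega_k=s(W\cap G_k)$.

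Now assume (2).  We construct increasing domains $U_k\Subset R$ that exhaust $R$, skeletons $S_k\subset\Omega_k$ controlling $U_k$ from points $o_k$, and arcs $\gamma_k\subset U_{k+1}\cap\Omega_k$ from $o_k$ to $o_{k+1}$.  Choose $U_1$ meeting $\Omega_1$ and obtain $S_1$ and $o_1$ from Lemma \ref{l:skeleton}.  Given the data up to $S_k$, let $E$ be the projection of the union of all the skeletons and arcs chosen so far.  Take $U_{k+1}\supset U_k$ as large as we please, and so large that the component $N$ of $U_{k+1}\cap\Omega_k$ containing $o_k$ meets $\Omega_{k+1}$.  The lemma gives $S_{k+1}$ with $p(S_{k+1})\cap E=\varnothing$ and $o_{k+1}\in N\cap\Omega_{k+1}$.  Choose $\gamma_k$ in $N$ by (G), applied to the thin set $E\cup p(S_{k+1})$.

The set $S=\bigcup(S_k\cup\gamma_k)$ is connected, and $p$ is injective on it.  The compact sets $p(S_k\cup\gamma_k)\subset p(\Omega_k)$ form a locally finite family in $X$.  Hence $\Sigma=p(S)$ is closed in $X$, and the inverse of $p|S$ is continuous.  A section of a local homeomorphism over a closed subset of a paracompact space extends to a neighbourhood (\cite{Godement1958}, II.3.3), so this inverse extends to a section $s$ over a neighbourhood $W_0$ of $\Sigma$.

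Let $W$ be a domain with $\Sigma\subset W\subset W_0$, and let $f\in\OO(s(W))$.  There are $F_k\in\OO(U_k)$ with $F_k=f$ near $o_k$.  Since $\gamma_k\subset U_{k+1}$, we have $F_{k+1}=f$ near $\gamma_k$, so $F_{k+1}=F_k$ on $U_k$.  The functions $F_k$ therefore define $F\in\OO(R)$.  It equals $f$ near $o_1$, and hence on the connected set $s(W)$.  Thus $s(W)$ is full.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:skeleton}]
We may assume that $E$ is a finite union of totally real affine subspaces.  There are four steps.  The first is a compactness statement, the second passes from a polyhedron to its faces of dimension $n$, the third treats a single ball, and the fourth joins balls on different sheets.

\smallskip
\noindent
{\it Step 1.}  {\it For each $o\in U\cap\Omega$, some domain $G\Subset\Omega$ controls $U$ from $o$.}  This is the known continuity of envelopes under increasing unions; here is the argument.

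Exhaust $\Omega$ by increasing domains $G_k\Subset\Omega$ containing $o$.  The inclusions induce maps $\widetilde G_k\to\widetilde G_{k+1}$ over $\C^n$.  Let $Z$ be their direct limit, in which two points are identified when they have the same image in some $\widetilde G_l$.  It is a connected space with a local homeomorphism to $\C^n$.  It is Hausdorff: if two balls in $\widetilde G_k$ with the same projection have intersecting images in $Z$, then their images in some $\widetilde G_l$ intersect and therefore coincide.

Every compact subset of $Z$ has a neighbourhood that lifts to some $\widetilde G_k$.  To see this, cover it by finitely many balls that lift.  Then increase $k$ until the lifts agree at one point of each nonempty pairwise intersection, and hence on the whole intersection.  In particular, the boundary distance of $Z$ is locally the increasing limit of the boundary distances of the $\widetilde G_k$, so $Z$ is Stein.

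The natural map $\Omega\to Z$ thus extends to a holomorphic map $R\to Z$.  Lifting the image of $\overline U$, we obtain a holomorphic map $U\to\widetilde G_k$.  After increasing $k$, it agrees with the natural map $G_k\to\widetilde G_k$ at $o$, and therefore near $o$.  Pulling back functions by this map shows that $G=G_k$ controls $U$ from $o$.

\smallskip
\noindent
{\it Step 2.}  {\it Let $T$ be a finite union of closed cells of a lattice in $\C^n$, and let $S$ be the union of their faces of real dimension $n$.  Every function holomorphic near $S$ extends holomorphically to a neighbourhood of $T$.}

Germs along finitely many closed faces can be glued if they agree along the intersections.  By induction on dimension, it therefore suffices to extend a function $f$, holomorphic near the relative boundary of a parallelepiped $Q$ of dimension $m>n$, to a neighbourhood of $Q$.  Let $Q$ be centred at $0$ and span the real subspace $L$.  Since $m>n$, $L$ contains a complex line, which we may take to be the $z_1$-axis.  Let $N$ be a small ball about $0$ in the real orthogonal complement of $L$.  For suitable $0<a<b<1$, $f$ is holomorphic near $(Q\setminus aQ)+N$.  Take a smooth function $\chi$ on $L$ with $\chi=0$ near $aQ$ and $\chi=1$ outside $bQ$, and extend it to be constant in the directions of $N$.

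The form $\alpha=\bar\partial(\chi f)$, extended by zero, is $\bar\partial$-closed on the open set $L+N$ and is supported in $bQ+N$.  Let $v$ be the Cauchy transform in $z_1$ of its $d\bar z_1$-coefficient.  Then $\bar\partial v=\alpha$, and $v$ vanishes on each line parallel to the $z_1$-axis that misses $bQ+N$.  As $m\geq 3$, such lines fill a nonempty open set.  The set $(L\setminus bQ)+N$ is connected, so $v$ vanishes on it.  Thus $\chi f-v$ is the required extension.

\smallskip
\noindent
{\it Step 3.}  {\it If $B\Subset B'$ are balls in $\C^n$, then some skeleton in $B'\setminus E$ controls $B$ from one of its points.}

The set $B'\setminus E$ is full in $B'$.  By Step 1, a domain $G\Subset B'\setminus E$ controls $B$ from a point $o$.  Choose a real basis of $\C^n$, any $n$ vectors of which are linearly independent over $\C$; a generic basis will do.  Take the lattice through $o$ generated by a small multiple of this basis, and let $T$ be the union of the closed cells that meet $G$.  Then $T$ is connected and $G\subset T\subset B'\setminus E$.  The union $S$ of the $n$-dimensional faces of $T$ is connected and thin, and it controls $B$ from $o$ by Step 2.

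\smallskip
\noindent
{\it Step 4.}  Take $o\in O$ and a domain $G\Subset\Omega$ as in Step 1.  Cover $G$ by balls $B_1,\dots,B_m$, each meeting $G$ and relatively compact in a larger ball in $\Omega$, with $o\in B_1\subset G\cap O$.  Apply Step 3 to their projections in turn, enlarging the thin set each time.  We obtain skeletons $S_j\subset\Omega$ controlling $B_j$ from points $o_j$, such that the sets $E,p(S_1),\dots,p(S_m)$ are mutually disjoint.

For each pair $i<j$ with $B_i\cap B_j\neq\varnothing$, choose an arc that runs in $B_i$ from $o_i$ to a point of $B_i\cap B_j$, and then in $B_j$ to $o_j$.  By (G), we can choose these arcs one after another so that the union $S$ of the arcs and the sets $S_j$ is a skeleton with $p(S)\cap E=\varnothing$.

Let $f$ be holomorphic near $S$, and let $f_j\in\OO(B_j)$ equal $f$ near $o_j$.  Continuing along the arcs, we see that $f_i=f_j$ near a point of $B_i\cap B_j$ whenever this set is nonempty, and hence on all of it.  So the functions $f_j$ define a holomorphic function on $G$, and its germ at $o$ extends to some $F\in\OO(U)$.  Then $F=f_1$ on $B_1$, so $S$ controls $U$ from $o_1\in O$.
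\end{proof}

\begin{example}  \label{e:coverings}
Every connected covering $p:R\to X$ of a pseudoconvex domain $X\subset\C^n$ is the envelope of a domain in $X$.  Indeed, $R$ is Stein.  Exhaust $X$ by $\OO(X)$-convex compact sets $A_k$.  By Hartogs' theorem, $X$ is the envelope of $X_k=X\setminus A_k$.  By theorems of Kerner (\cite{Kerner1961}; see also \cite{Royden1963}, \cite{NemirovskiShafikov2005}), the map $\pi_1(X_k)\to\pi_1(X)$ is surjective, and the universal covering of $X$ is the envelope of the universal covering of $X_k$.  Thus $\Omega_k=p^{-1}(X_k)$ is connected and $\pi_1(\Omega_k)\to\pi_1(R)$ is surjective.  A holomorphic function on $\Omega_k$ therefore induces a $\pi_1(R)$-invariant holomorphic function on the universal covering of $X$.  Hence $\Omega_k$ is full, and Theorem \ref{t:criterion} applies.
\end{example}

A Stein Riemann domain need not satisfy the criterion, however simple it may be as a manifold.

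\begin{example}  \label{e:failure}
Let $R$ be the ball of radius $4$ about $0$ in $\C^n$, and let $p(z)=(e^{z_1},z_2,\dots,z_n)$.  This Riemann domain has two sheets.  Suppose $p$ is injective on a full set $\Omega$.  Every point of $\partial R$ lies in $\overline\Omega$, for otherwise some complex hyperplane would meet $R$ and miss $\Omega$.  Let $v=(2\pi i,0,\dots,0)$.  If $z\in\Omega$ and $z+v\in\partial R$, then $\Omega$ contains a point $z'$ so close to $z+v$ that $z'-v\in\Omega$, contradicting injectivity.  So the connected set $\Omega$ lies on one side of the sphere $\lvert z+v\rvert=4$.  But $\partial R$ has points strictly on each side of it.  Hence $(R,p)$ is not the envelope of a domain in $\C^n$.
\end{example}

\section{Generic projections and the classification of envelopes}

\noindent
We now allow the projection to vary.  The following approximation theorem is proved in the next section.

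\begin{theorem}  \label{t:runge}
Let $R$ be a connected Stein manifold of dimension $n$, $w:R\to\C^{n-1}$ be a holomorphic submersion, and $V$ be a nowhere vanishing holomorphic vector field on $R$ with $Vw=0$.  Let $K$ be a nonempty $\OO(R)$-convex compact set.  Let $h$ be holomorphic near $K$, and suppose $Vh$ has a holomorphic logarithm near $K$.  Then $h$ can be uniformly approximated on $K$ by functions $h'\in\OO(R)$ such that $Vh'$ has no zeros, that is, such that $(h',w)$ is a local biholomorphism.
\end{theorem}

Let $\I$ be the set of local biholomorphisms $R\to\C^n$, with the compact-open topology.  It is a $G_\delta$ subset of the Fr\'echet space $\OO(R)^n$, so it is a Baire space.  We write $\lVert z\rVert=\max\lvert z_j\rvert$.

\begin{theorem}  \label{t:generic}
Let $R$ be a connected Stein manifold of dimension $n\geq 2$.  For every $p$ in a dense $G_\delta$ subset of $\I$, the set $R_r=\{x\in R:\lVert p(x)\rVert>r\}$ is full for every $r>0$, and $(R,p)$ is the envelope of holomorphy of a domain in $\C^n$.
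\end{theorem}

\begin{proof}
The last assertion follows from the first by Theorem \ref{t:criterion}, with $X=\C^n$ and $\Omega_k=R_k$.

Exhaust $R$ by increasing domains $U_k\Subset R$.  Let $\I_k$ consist of those $p\in\I$ for which there is a Stein domain $P$ with $U_k\subset P\Subset R$ and a full subset $\Omega$ of $P$ with $\lVert p\rVert>k$ on $\overline\Omega$.  Clearly, $\I_k$ is open.  We will show that it is dense, and that every $p\in\bigcap\I_k$ has the stated property.

\smallskip
\noindent
{\it Step 1.}  Let $K\supset U_k$ be compact and connected.  We first find $P\supset K$ and a full subset of $P$ that is covered by two sets, each of which can be separated from $K$ by a holomorphic function.

By a theorem of Bishop \cite{Bishop1961}, there is a holomorphic map $g:R\to\C^n$ that is almost proper: each component of the preimage of a compact set is compact.  After scaling, $\lVert g\rVert<\tfrac 1{30}$ on $K$.  Let $P$ be the component of $g^{-1}(\D^n)$ containing $K$.  Then $P\Subset R$ is Stein and $g:P\to\D^n$ is proper, hence finite.  The Hartogs figure
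\[ H=\{z\in\D^n:\Re z_1>\tfrac 1 2\ \textrm{ or }\ \lvert z_2\rvert^2>\tfrac 3 4\} \]
is full in $\D^n$.  A finite map between manifolds of the same dimension is flat, so $g_*\OO_P$ is locally free, and therefore free by Grauert's Oka principle.  Its sections over $H$ thus extend to $\D^n$.  This means that $\Omega=P\cap g^{-1}(H)$ is full in $P$.

As in the usual proof of Bochner's tube theorem, we use a quadric.  Let $f_\pm=g_1-2g_2^2\pm 4g_2$.  On $K$ we have $\lvert f_\pm\rvert<\tfrac 1 4$.  On $\Omega$, since $\lvert\Re g_2\rvert<1$,
\[ \max\{\Re f_+,\Re f_-\}=\Re g_1-2\Re g_2^2+4\lvert\Re g_2\rvert\geq\Re g_1+2\lvert g_2\rvert^2>\tfrac 1 2. \]
Take an $\OO(R)$-convex compact set $L\supset P$ and let
\[ K_\pm=L\cap\{\Re f_\pm\leq\tfrac 1 4\},\qquad L_\pm=L\cap\{\Re f_\pm\geq\tfrac 1 2\}. \]
Then $K\subset K_+\cap K_-$ and $\overline\Omega\subset L_+\cup L_-$.  Two disjoint compact convex sets in $\C$ have a polynomially convex union, so both $K_+\cup L_+$ and $K_-\cup L_-$ are $\OO(R)$-convex.

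\smallskip
\noindent
{\it Step 2.}  Let $p\in\I$.  Apply Theorem \ref{t:runge} with $w=(p_2,\dots,p_n)$ and $V=\partial/\partial p_1$ to the function $h$ that equals $p_1$ near $K_+$ and $p_1+c$ near $L_+$, where $c$ is a large constant.  Note that $Vh=1$.  We obtain $(p_1',p_2,\dots,p_n)\in\I$ with $p_1'$ as close to $p_1$ on $K$ as we wish, and $\lvert p_1'\rvert>k$ on $L_+$.

Apply the theorem again, now with $w=(p_1',p_3,\dots,p_n)$ and the sets $K_-$ and $L_-$.  This replaces $p_2$ by a function $p_2'$ that is close to it on $K$ and has $\lvert p_2'\rvert>k$ on $L_-$.  Since $p_1'$ is left unchanged, the resulting map lies in $\I_k$.  As $K$ can be arbitrarily large, $\I_k$ is dense.

\smallskip
\noindent
{\it Step 3.}  Let $p\in\bigcap\I_k$, $r>0$, and $f\in\OO(R_r)$.  For $k\geq r$, take $P$ and $\Omega$ as in the definition of $\I_k$.  Then $\Omega\subset R_r$, so $R_r\neq\varnothing$ and $f|\Omega$ extends to $F_k\in\OO(P)$.  We claim that $F_k=f$ on all of $P\cap R_r$.

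Let $x\in P\cap R_r$, say $\lvert p_j(x)\rvert>r$.  The component $Y$ through $x$ of the level set of $p_j|P$ is a closed complex hypersurface in $P$, contained in $R_r$.  Its complement in $P$ is connected and Stein, so it carries a holomorphic function that does not extend to $P$.  Since $\Omega$ is full in $P$, $Y$ must meet $\Omega$.  Thus every component of $P\cap R_r$ meets $\Omega$, and the claim follows.

Once $k$ is so large that $U_k$ meets $R_r$, we conclude that $F_l=F_k$ on $U_k$ for all $l\geq k$.  These functions define an extension of $f$ to $R$.
\end{proof}

We have arrived at our main result.  Recall that a Stein manifold is parallelisable if its tangent bundle is trivial as a complex vector bundle.  By Grauert's Oka principle, topological and holomorphic triviality are equivalent.

\begin{theorem}  \label{t:main}
A complex manifold $R$ of dimension $n\geq 2$ is biholomorphic to the envelope of holomorphy of a domain $W$ in $\C^n$ if and only if it is connected, Stein, and parallelisable.  The domain $W$ can be chosen to have smooth real-analytic boundary and arbitrarily small volume.
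\end{theorem}

\begin{proof}
The conditions are clearly necessary.  If they hold, then there is a holomorphic submersion $w:R\to\C^{n-1}$ by a theorem of Forstneri\v c (\cite{Forstneric2003}, Corollary 2.7).  The line bundle $\ker dw$ is isomorphic to $\det TR$, so it is spanned by a holomorphic vector field $V$.  Theorem \ref{t:runge}, with $K$ a point, shows that $\I\neq\varnothing$.  Now choose $p$ by Theorem \ref{t:generic}.

Take $\Sigma$ and $W_0$ from Theorem \ref{t:criterion} with $X=\C^n$.  Since $\Sigma$ has measure zero, we may shrink $W_0$ to have arbitrarily small volume.  By Whitney's approximation theorem, there is a real-analytic function on $\C^n$ that is negative on $\Sigma$ and greater than $1$ outside $W_0$.  Let $W$ be the component containing $\Sigma$ of its sublevel set at a regular value in $(0,1)$.
\end{proof}

\begin{example}
A Stein surface has the homotopy type of a $2$-dimensional complex.  Hence the envelopes of domains in $\C^2$ are exactly the connected Stein surfaces with $c_1=0$.  In every dimension $n\geq 2$, the envelopes include all contractible Stein manifolds, all connected Stein Lie groups, and all smooth connected closed hypersurfaces in $\C^{n+1}$, which are parallelisable by \cite{Forster1967}.  Every connected Stein manifold $Y$ is a holomorphic retract of an envelope of higher dimension, namely the total space of a holomorphic vector bundle $N$ of positive rank with $TY\oplus N$ trivial.  Also, the algebra of holomorphic functions on any Riemann domain over $\C^n$ is isomorphic to $\OO(W)$ for some domain $W$ in $\C^n$ itself.
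\end{example}

The domains constructed in Theorem \ref{t:main} are unbounded.  We do not know which manifolds are envelopes of bounded domains.

\section{Functions without critical points on the fibres of a submersion}

\noindent
In this section we prove Theorem \ref{t:runge}, keeping its notation.  For a compact set $M\subset R$, let $\N(M)$ be the set of functions $h$ holomorphic near $M$ such that $Vh$ has a continuous, hence holomorphic, logarithm near $M$.

A {\it box} is an open set $U\Subset R$ together with a holomorphic function $t=\xi+i\eta$ near $\overline U$, such that $(w,t)$ is a biholomorphism near $\overline U$ and maps $U$ onto the product $Q\times D$ of a polydisc and a disc.  We identify $U$ with $Q\times D$.  In a box, $V=\kappa\,\partial_t$, where $\kappa$ is holomorphic without zeros, and we let $V$ act on smooth functions by this formula.  We also fix a closed holomorphic embedding $\iota:R\to\C^m$ and a holomorphic map $\nu$ from a neighbourhood of $\iota(R)$ to $R$ with $\nu\circ\iota=\operatorname{id}$.

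\begin{lemma}  \label{l:cap}
Let $M$ be a compact set properly containing $K$.  There is a box $U=Q\times D$, with $D$ centred at $0$, such that $\overline U\cap K=\varnothing$, $\eta<0$ on $M\cap\partial U$, and $\eta>0$ at some point of $M\cap U$.
\end{lemma}

\begin{lemma}  \label{l:extension}
Let $M$ and $U$ be as in Lemma \ref{l:cap}, and suppose $M$ is $\OO(R)$-convex.  Then $M'=M\setminus\{x\in U:\eta(x)>0\}$ is $\OO(R)$-convex, and every $h\in\N(M')$ is a uniform limit on $K$ of functions in $\N(M)$.
\end{lemma}

The theorem follows quickly from these two lemmas.

\begin{proof}[Proof of Theorem \ref{t:runge}]
Let $L\supset K$ be compact and $\OO(R)$-convex.  Consider the $\OO(R)$-convex compact sets $M$ with $K\subset M\subset L$ such that every function in $\N(M)$ is a uniform limit on $K$ of functions in $\N(L)$.  The set $L$ is one of them.  So is the intersection of any chain of them, because each neighbourhood of the intersection contains a member of the chain.  By Zorn's lemma, there is a minimal one, and by Lemmas \ref{l:cap} and \ref{l:extension} it must be $K$.  Thus functions in $\N(K)$ can be approximated on $K$ by functions in $\N(L)$.

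Now exhaust $R$ by $\OO(R)$-convex compact sets $K=K_0\subset K_1\subset\cdots$, each in the interior of the next.  Starting from $h_0=h$, choose $h_j\in\N(K_j)$ with $h_{j+1}$ very close to $h_j$ on $K_j$.  The limit $h'\in\OO(R)$ is close to $h$ on $K$, and we can ensure that $Vh'$ is not identically zero.  By Hurwitz's theorem, $Vh'$ has no zeros.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cap}]
It suffices to find $x_1\in M\setminus K$ and a holomorphic function $F$ near $x_1$, such that $VF(x_1)\neq 0$ and $\Re F|M$ has a strict local maximum at $x_1$.  We can then take $t=i(F-F(x_1)+c)$ in a small neighbourhood of $x_1$, with $c>0$ small enough.

Choose $g\in\OO(R)$ with $\max_M\lvert g\rvert>\max_K\lvert g\rvert$.  For small $\epsilon>0$, the Euclidean norm of $\Phi=(g,\epsilon\iota)$ attains its maximum on $M$ at a point $x_0\notin K$.  The function $f=2\langle\Phi-\Phi(x_0),\Phi(x_0)\rangle$ is holomorphic, and $\Re f\leq-\lvert\Phi-\Phi(x_0)\rvert^2$ on $M$.  Take coordinates $z$ centred at $x_0$ with $z_j=w_j-w_j(x_0)$ for $j<n$, and write $f_n=\partial f/\partial z_n$.  Let $M_0=M\cap\{\lvert z\rvert\leq r\}$, where $r>0$ is so small that $M_0\cap K=\varnothing$.  Multiplying $f$ by a positive constant and adding a small multiple of $z_n^2$, we arrange that
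\[ f(0)=0,\qquad \Re f\leq-\lvert z\rvert^2\ \textrm{ on }M_0,\qquad \frac{\partial f_n}{\partial z_n}(0)\neq 0. \]
If $f_n(0)\neq 0$, we are done.  Otherwise $f_n(z)=v\cdot z+O(\lvert z\rvert^2)$ with $v_n\neq 0$, the dot denoting the bilinear product.

Let $a=\lambda v$, where $\lambda\in\C$ is small and $\lambda^2v_n>0$.  Suppose $\Re(f+a\cdot z)$ attains its maximum on $M_0$ at $z$.  The maximum is nonnegative, so $\Re(a\cdot z)\geq\lvert z\rvert^2$, that is, $\lvert z-\bar a/2\rvert\leq\lvert a\rvert/2$.  Hence $\lvert z\rvert\leq\lvert a\rvert$ and
\[ \big\lvert v\cdot z-\tfrac 1 2\bar\lambda\lvert v\rvert^2\big\rvert\leq\tfrac 1 2\lvert\lambda\rvert\lvert v\rvert^2. \]
Since $a_n=\lambda v_n$ is a positive multiple of $\bar\lambda$, it follows that $\lvert a_n+v\cdot z\rvert\geq\lvert\lambda v_n\rvert$.  We can therefore fix $\lambda$ so small that $\lvert z\rvert<r$ and $f_n(z)+a_n\neq 0$ at every maximum point $z$.

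For $\delta>0$, let $z^\delta$ be a maximum point of $\Re(f+a\cdot z)+\delta\lvert z\rvert^2$ on $M_0$, and set $F=f+(a+2\delta\overline{z^\delta})\cdot z$.  Then $\Re(F-F(z^\delta))\leq-\delta\lvert z-z^\delta\rvert^2$ on $M_0$.  As $\delta\to 0$, the points $z^\delta$ cluster only at the maximum points just considered.  So for small $\delta$ we have $\lvert z^\delta\rvert<r$ and $F_n(z^\delta)\neq 0$, and we take $x_1=z^\delta$.
\end{proof}

To prove Lemma \ref{l:extension}, we first construct smooth functions that fail to be holomorphic only in a narrow strip.  The next lemma corrects them.  It plays the role of the splitting lemma in \cite{Forstneric2003}.

\begin{lemma}  \label{l:straightening}
Let $G$ be an open neighbourhood of an $\OO(R)$-convex compact set $M$.  Let $g_k:G\to\C$, $k\geq 1$, be smooth functions such that each $Vg_k$ has a continuous logarithm on $G$, and let $\epsilon_k\to 0$.  Suppose $G$ is a union of boxes, in each of which the following hold for all $k$.
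\begin{enumerate}
\item  $g_k$ is holomorphic in $w$ for fixed $t$.
\item  $\mu_k=\partial_{\bar t}g_k/\partial_tg_k$ satisfies $\lvert\mu_k\rvert\leq\tfrac 1 2$, and $\mu_k=0$ where $\lvert\eta\rvert\geq\epsilon_k$.
\end{enumerate}
Then there is a neighbourhood $G'\subset G$ of $M$ and, for large $k$, smooth open embeddings $\Psi_k:G'\to R$ converging uniformly to the inclusion, such that $g_k\circ\Psi_k^{-1}\in\N(M)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:extension}]
Choose $c>0$ and an open neighbourhood $G$ of $M$ such that $\eta<-c$ on $G\cap\partial U$.  The function equal to $\max\{\eta,0\}$ on $G\cap U$ and to $0$ elsewhere is plurisubharmonic on $G$, and $M'$ is its zero set in $M$.  Since $M$ has a Stein Runge neighbourhood in $G$, it follows that $M'$ is $\OO(R)$-convex.

By the Oka--Weil theorem, we may assume that $h\in\OO(R)$.  Approximating a logarithm of $Vh$ on $M'$ by $v\in\OO(R)$, we obtain
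\[ Vh=e^v(1+b),\qquad b\in\OO(R),\qquad \lvert b\rvert<\tfrac 1{200}\ \textrm{ on }M'. \]
Shrink $G$ so that $\lvert b\rvert<\tfrac 1{200}$ on $G\setminus\{x\in U:\eta(x)>0\}$.  On $\overline U$ we have $\partial_th=q(1+b)$, where $q=e^v/\kappa$ has no zeros.

\smallskip
\noindent
{\it Step 1.}  We apply convex integration along the diameter $I=\overline D\cap\R$.  Define a continuous $2\pi$-periodic function $\sigma$ on $\R$ by $\sigma(\theta+\sin\theta)=2e^{i\theta}$.  For every $\beta\in\C$,
\begin{equation}  \label{eq:mean}
\frac 1{2\pi}\int_0^{2\pi}e^{\beta\sigma(s)}\,ds=\frac 1{2\pi}\int_0^{2\pi}(1+\cos\theta)\exp(2\beta e^{i\theta})\,d\theta=1+\beta.
\end{equation}
For $k\geq 2$, choose a polynomial $\sigma_k$ with $\lvert\sigma_k(\xi)-\sigma(k\xi)\rvert<1/k$ for $\xi\in I$, and define a holomorphic function near $\overline U$ by
\[ H_k(w,t)=h(w,0)+\int_0^tq(w,\tau)\exp\big(b(w,\tau)\sigma_k(\tau)\big)\,d\tau. \]
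Then $VH_k=e^{v+b\sigma_k}$.  Let $A_k=H_k-h$.  The functions $q$ and $b$ are uniformly continuous on $\overline Q\times I$, so averaging over the periods of $\sigma(k\,\cdot)$ and using (\ref{eq:mean}) gives
\[ \delta_k=\max_{\overline Q\times I}\lvert A_k\rvert\to 0. \]
Also, $\partial_tA_k=q(e^{b\sigma_k}-1-b)$, so
\begin{equation}  \label{eq:derivative}
\lvert\partial_tA_k\rvert\leq\lvert q\rvert/20\quad\textrm{wherever }\lvert b\rvert\leq\tfrac 1{100}\textrm{ and }\lvert\sigma_k\rvert\leq 3.
\end{equation}

\smallskip
\noindent
{\it Step 2.}  We interpolate between $h$ and $H_k$.  Let $\epsilon_k=\delta_k^{1/2}+1/k$, and consider only $k$ with $\epsilon_k<c$.  Choose $\epsilon_k'>0$ so small that $\lvert A_k\rvert\leq\epsilon_k^2$ and $\lvert\sigma_k\rvert\leq 3$ on $\overline U\cap\{\lvert\eta\rvert\leq\epsilon_k'\}$.  Take smooth functions $\chi_k:\R\to[0,1]$ and $\lambda_k:\R\to[-\epsilon_k',\infty)$ with
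\begin{gather*}
\chi_k(\eta)=1\ \textrm{ and }\ \lambda_k(\eta)=\eta\ \textrm{ for }\eta\geq 0,\qquad \chi_k(\eta)=0\ \textrm{ for }\eta\leq-\epsilon_k, \\
\lvert\chi_k'\rvert\leq 2/\epsilon_k,\qquad 0\leq\lambda_k'\leq 1.
\end{gather*}
Define a smooth function $g_k$ on $G$ as $h$ outside $U$, and by
\[ g_k(w,t)=h(w,t)+\chi_k(\eta)A_k\big(w,\xi+i\lambda_k(\eta)\big) \]
on $G\cap U$.  There it is holomorphic in $w$, equal to $H_k$ for $\eta\geq 0$, and equal to $h$ for $\eta\leq-\epsilon_k$.

Consider a point $(w,t)\in G\cap U$ with $-\epsilon_k\leq\eta\leq 0$.  The point $(w,\xi+i\lambda_k(\eta))$ lies in $U$, within distance $\epsilon_k$ of it.  For large $k$, uniform continuity and (\ref{eq:derivative}) show that $\lvert\partial_tA_k\rvert\leq\lvert q(w,t)\rvert/10$ at the second point.  Therefore, at $(w,t)$ and for large $k$, both $\partial_t(g_k-h)$ and $\partial_{\bar t}(g_k-h)$ have modulus at most $\lvert q\rvert/10+\epsilon_k\leq\lvert q\rvert/5$.  It follows that
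\[ \lvert e^{-v}Vg_k-1\rvert=\lvert\partial_tg_k/q-1\rvert<\tfrac 1 4,\qquad \lvert\partial_{\bar t}g_k\rvert\leq\tfrac 1 2\lvert\partial_tg_k\rvert. \]

A continuous logarithm of $Vg_k$ on $G$ is given by $v+b\sigma_k$ on $G\cap U\cap\{\eta\geq 0\}$, and elsewhere by $v$ plus the principal logarithm of $e^{-v}Vg_k$.  The two formulas agree where $\eta=0$, since $\lvert b\sigma_k\rvert<1$ there.  To verify the remaining hypotheses of Lemma \ref{l:straightening}, cover $G\cap U$ by small boxes with the coordinate $t$.  Every other point of $G$ has a neighbourhood on which $g_k=h$ for all $k$, and any box inside it will do.

The lemma gives $g_k\circ\Psi_k^{-1}\in\N(M)$.  Since $g_k=h$ on a fixed neighbourhood of $K$, these functions converge to $h$ uniformly on $K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:straightening}]
By (2), $(w,g_k):G\to\C^n$ is a local diffeomorphism.  Let $J_k$ be the complex structure on $G$ that makes it holomorphic, and let $J$ be the given structure.  We construct $\Psi_k$ as a $(J_k,J)$-holomorphic embedding with $w\circ\Psi_k=w$, and then check the condition on the logarithm.

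Take a smooth strictly plurisubharmonic exhaustion $\rho$ of $R$ with $\rho<0$ on $M$ and $\{\rho\leq 3\}\subset G$, and write $G_a=\{\rho<a\}$.  All assertions below are made for sufficiently large $k$.  We use without comment the fact that an open embedding uniformly close to the inclusion covers any given compact subset of its domain.

\smallskip
\noindent
{\it Step 1.}  Choose finitely many of the boxes $Q_j\times D_j$, and discs $D_j'\Subset D_j$, such that the sets $U_j=Q_j\times D_j'$ cover $\{\rho\leq 3\}$.  Let $\theta_j:\C\to[0,1]$ be smooth with compact support in $D_j$ and equal to $1$ on $D_j'$.  For $w\in Q_j$, let $f_{jk}(w,\cdot)$ be the quasiconformal homeomorphism of $\C$ with Beltrami coefficient $\theta_j\mu_k(w,\cdot)$ and expansion $t+O(1/t)$ at infinity.

The coefficient is smooth, holomorphic in $w$, and bounded by $\tfrac 1 2$.  By the theorem of Ahlfors and Bers \cite{AhlforsBers1960} and elliptic regularity, $f_{jk}$ is smooth, holomorphic in $w$, and a diffeomorphism in $t$.  Moreover, for a fixed exponent $s>2$, $\sup\lvert f_{jk}(w,t)-t\rvert$ is bounded by a constant times the $L^s$-norm of the coefficient.  The area of the support of the coefficient tends to $0$, so $f_{jk}\to t$ uniformly as $k\to\infty$.

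We view $\phi_{jk}=(w,f_{jk})$ as an embedding $U_j\to R$; it tends uniformly to the inclusion.  It is $(J_k,J)$-holomorphic, because both $df_{jk}$ and $dg_k$ lie in the span of $dw_1,\dots,dw_{n-1}$ and $dt+\mu_k\,d\bar t$.  Hence the transition maps $\phi_{jk}\circ\phi_{ik}^{-1}$ are holomorphic in the usual sense.  They therefore tend to the identity with all derivatives on compact subsets of $U_i\cap U_j$.

Take smooth functions $\chi_j$ with compact support in $U_j$ and with sum $1$ near $\{\rho\leq 3\}$.  On $G_3$, define
\[ \Theta_k=\nu\circ\sum_j(\chi_j\iota)\circ\phi_{jk}, \]
each term being extended by zero.  Then $\Theta_k\circ\phi_{ik}^{-1}$ tends to the identity with all derivatives on compact subsets of $U_i\cap G_3$.  It follows that $\Theta_k$ embeds $G_{5/2}$ and tends uniformly to the inclusion there.  It also follows that the complex structures $J_k'=(\Theta_k)_*J_k$ tend to $J$ with all derivatives near $\overline G_2$.

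\smallskip
\noindent
{\it Step 2.}  We remove this small deformation, as in Hamilton's stability theorem \cite{Hamilton1977}; only an interior version is needed.  The function $\rho$ is strictly plurisubharmonic near $\overline G_2$ with respect to $J_k'$, so $(G_2,J_k')$ is Stein.  The K\"ahler metrics with potential $\rho$ converge smoothly on $\overline G_2$, so their curvatures are uniformly bounded.  The $L^2$-existence theorem for $\bar\partial$ \cite{Demailly1982}, with a fixed large multiple of $\rho$ as the weight, thus gives maps $u_k:G_2\to\C^m$ with
\[ \bar\partial_{J_k'}u_k=\bar\partial_{J_k'}\iota,\qquad \lVert u_k\rVert_{L^2}\leq C\lVert\bar\partial_{J_k'}\iota\rVert_{L^2}\to 0. \]
By interior elliptic estimates, $u_k\to 0$ in $C^1$ on compact subsets of $G_2$.  So $\Lambda_k=\nu\circ(\iota-u_k)$ is a $(J_k',J)$-holomorphic embedding of $G_{3/2}$ that tends to the inclusion.

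Since $w$ is $J_k$-holomorphic, the maps $w^k=w\circ(\Lambda_k\circ\Theta_k)^{-1}$ are holomorphic on $G_1$, and they tend to $w$.  By Cartan's Theorem B, there are holomorphic vector fields $V_1,\dots,V_{n-1}$ on $R$ with $V_jw_i=\delta_{ij}$.  Let $\Gamma_k(x)$ be the image of $x$ under the time-one flow of $\sum a_jV_j$, where $a=w^k(x)-w(x)$.  Then $\Gamma_k$ is holomorphic, tends to the inclusion, and satisfies $w\circ\Gamma_k=w^k$.  Hence
\[ \Psi_k=\Gamma_k\circ\Lambda_k\circ\Theta_k \]
is a $(J_k,J)$-holomorphic embedding of $G'=G_{1/2}$ with $w\circ\Psi_k=w$, and it tends uniformly to the inclusion.  In particular, $h_k=g_k\circ\Psi_k^{-1}$ is holomorphic.

\smallskip
\noindent
{\it Step 3.}  It remains to find a logarithm of $Vh_k$ near $M$.  Let $\tau_s$ be the local flow of $V$ in complex time $s$.  As $\Psi_k$ preserves $w$, we have $\Psi_k(x)=\tau_{c_k(x)}(x)$ with $c_k$ smooth and $c_k\to 0$ uniformly.  Fix $s_0>0$ such that $\tau_s(x)\in G'\setminus\{x\}$ whenever $x\in G_{1/4}$ and $0<s\leq s_0$.  For such $x$ and $s$, let
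\[ \Delta_s(x)=1+\frac{c_k(\tau_s(x))-c_k(x)}{s}. \]
This function extends continuously to $s=0$.  It has no zeros for $s>0$, because $\Psi_k$ is injective, and $\lvert\Delta_{s_0}-1\rvert<1$ for large $k$.  Differentiating $g_k=h_k\circ\Psi_k$ along the real flow gives
\[ Vg_k+\overline Vg_k=\big((Vh_k)\circ\Psi_k\big)\,\Delta_0. \]
Since $\lvert\overline Vg_k\rvert\leq\tfrac 1 2\lvert Vg_k\rvert$, the left-hand side has no zeros and has a continuous logarithm.  So $\Delta_0$ has no zeros either, and the homotopy $\Delta_s$ shows that it has a continuous logarithm.  Hence $Vh_k$ has one on the neighbourhood $\Psi_k(G_{1/4})$ of $M$.
\end{proof}

\section{Envelopes and spaces of analytic discs}

\noindent
Let $W$ be a domain in $X=\C^n$.  Following \cite{LarussonPoletsky2013}, let $\A_X^W$ be the space of continuous maps $f:\overline\D\to X$, holomorphic on $\D$, with $f(\T)\subset W$.  It is an open subset of a Banach space.  Two such discs are centre-homotopic if a path in $\A_X^W$ joins them along which the centre $f(0)$ stays fixed.  By \cite{LarussonPoletsky2013}, Section 3, the centre map induces a local homeomorphism from the quotient space $X_W$ to $X$.  Let $X_W^0$ be the component of $X_W$ containing the classes of the constant discs.  It is the image of the component $\A_0$ of $\A_X^W$ containing those discs.

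We call a Riemann domain $Y$ the {\it largest Hausdorff quotient} of $X_W^0$ if there is a continuous surjection $X_W^0\to Y$ over $X$ through which every continuous map over $X$ from $X_W^0$ to a Riemann domain factors.  The next proposition is a reformulation of J\"oricke's theorem.

\begin{proposition}  \label{p:quotient}
The envelope of holomorphy $\widetilde W$ is the largest Hausdorff quotient of $X_W^0$.
\end{proposition}

\begin{proof}
Embed $\widetilde W$ as a closed submanifold of some $\C^m$, and let $s:W\to\widetilde W$ be the natural section.  The Fourier coefficients of $s\circ f|\T$ of negative index are holomorphic functions of $f\in\A_0$.  They vanish on the open set of discs contained in $W$, so they vanish identically.  Thus $s\circ f|\T$ bounds an analytic disc $\tilde f$, which lies in $\widetilde W$ and lifts $f$.  The map $f\mapsto\tilde f(0)$ is continuous, and it is constant on centre-homotopy classes because the fibres of $\widetilde W$ are discrete.  It induces a continuous map $\alpha:X_W^0\to\widetilde W$ over $X$.

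J\"oricke \cite{Joricke2009} considers the class $\mathscr G_0$ of immersed analytic discs with boundary in $W$ that can be deformed through such discs to a small disc in $W$.  Let $\sim$ be the smallest equivalence relation on $\mathscr G_0$ with the following two properties.
\begin{itemize}
\item  Discs contained in $W$ that have the same centre are equivalent.
\item  Equivalence is preserved by homotopies of pairs of discs with a common centre, which is allowed to move.
\end{itemize}
Her theorem states that $f\mapsto\tilde f(0)$ induces a bijection from the set of equivalence classes onto $\widetilde W$.  In particular, $\alpha$ is surjective.

Let $\beta$ be a continuous map over $X$ from $X_W^0$ to a Riemann domain $Y$.  The relation of having the same image under $\beta$ has the first property, since a disc in $W$ is centre-homotopic to a constant disc.  It has the second by uniqueness of path lifting in $Y$.  So $\beta$ induces a map $\beta':\widetilde W\to Y$ over $X$.  This map is continuous, because the small translates of a disc $f\in\mathscr G_0$ parametrise a neighbourhood of $\tilde f(0)$.  The maps $\beta'\circ\alpha$ and $\beta$ agree on the classes of constant discs.  Since $X_W^0$ is connected and $Y$ is Hausdorff, they agree everywhere.
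\end{proof}

Together with Theorem \ref{t:main}, this determines which manifolds can be built from analytic discs in this way.

\begin{theorem}  \label{t:discs}
Let $X=\C^n$, $n\geq 2$.  As $W$ ranges over the domains in $X$, the largest Hausdorff quotients of the spaces $X_W^0$ are, up to biholomorphism, exactly the connected parallelisable Stein manifolds of dimension $n$.
\end{theorem}

\end{document}
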